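\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Non-stationary vacuum black holes and infinite non-uniqueness in toroidal compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
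We consider the vacuum Einstein equations, with no cosmological constant, for space-times asymptotic to the product of four-dimensional Minkowski space and a flat torus of dimension $d\ge3$. For every such torus we construct analytic black holes that are {\em periodic} in time and have {\em no Killing field that is timelike near infinity}. They carry a standing gravitational wave, and they bifurcate from the product of a Kerr metric with the torus at every non-zero subextremal spin. The proof reduces the problem to an elliptic Einstein--wave map system, which is solved by a Lyapunov--Schmidt argument in a class of {\em reversible} fields. We then show that, for a dense set of subextremal masses and angular momenta, there are {\em infinitely many} such black holes with the same mass, angular momentum, horizon topology and asymptotic torus.
\end{abstract}

\section{Introduction}

An isolated gravitating system is expected to radiate for as long as it moves. Its possible end states should therefore be stationary, and a black hole among them should be determined by a few conserved charges. We examine both expectations for the vacuum equations
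\begin{equation}\label{EVE}
\Ric(G)=0
\end{equation}
in the presence of compact extra dimensions, so that $G$ is asymptotic to $\R^{1+3}\times\T^d$ for a given flat torus $\T^d$. We call $G$ {\em stationary} if it has a Killing field that is timelike throughout some neighborhood of spatial infinity.

For $d=0$ both expectations are well supported. Time-periodic, asymptotically flat solutions of \eqref{EVE} are stationary near infinity, under suitable regularity assumptions, by the work of Alexakis and Schlue \cite{AS}; see \cite{BST,GS} for earlier results. Axisymmetric stationary black holes have only two degrees of freedom \cite{Carter}, and proofs of the nonlinear stability of the whole subextremal Kerr family have recently appeared \cite{Hintz,Szeftel}. A massive matter field changes the picture. The Klein--Gordon equation on Kerr has time-periodic bound states at the threshold of superradiance \cite{Hod,SR}. These were continued to solutions of the Einstein--Klein--Gordon system numerically by Herdeiro and Radu \cite{HR} and rigorously by Chodosh and Shlapentokh-Rothman \cite{CSR}. In those solutions the matter oscillates, but the metric is stationary.

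For $d\ge1$, momentum along the torus gives a mass to the gravitational field itself, and superradiant bound states occur in vacuum \cite{CL,MP}. The closest earlier work is that of Dias, Ishii, Murata, Santos and Way, who continued such states on the six-dimensional equal-spin Myers--Perry string by numerical computation and formal expansions. A wave travelling along the string gives a {\em helical} black string \cite{DIMSW2}. It is time-periodic in one frame, but it is stationary in the above sense. A standing wave gives a {\em resonator} string \cite{DIMSW1}, which is not stationary and is named after the numerical anti-de Sitter solutions of \cite{DSW}. For the Kerr string, the linear thresholds were studied in \cite{DS}, where nonlinear constructions are proposed as a next step. We know of no published proof that a non-stationary time-periodic black hole exists for \eqref{EVE}.

In this paper we prove that such black holes exist for every flat torus with $d\ge3$ and every non-zero subextremal spin (Theorem \ref{thm-bh}). We also prove that uniqueness fails by an infinite factor. For a dense set of Kerr parameters, infinitely many of these black holes have exactly the mass and angular momentum of the Kerr solution (Theorem \ref{thm-charges}).

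The obstacle to continuing a standing wave $e^{-i\omega t}\cos z$ is its square. This contains a harmonic of frequency $2\omega$ that does not depend on $z$, hence is massless and radiates. We remove it by polarizing the wave circularly in two further directions of the torus. Thus we use metrics
\begin{equation}\label{ansatz}
g+\sum_{i,j=1}^2H_{ij}(u)\,dy_i\,dy_j,\qquad
H(u)=\begin{pmatrix}u_0+u_1&u_2\\u_2&u_0-u_1\end{pmatrix},
\end{equation}
where $g$ is five-dimensional, $u=u_1+iu_2$ is a function on the same five-dimensional manifold, and $u_0=\sqrt{1+|u|^2}$. The reduced equations are invariant under $u\mapsto e^{i\alpha}u$, so no higher harmonics in time are generated. A half-period symmetry in $z$ keeps every Fourier mode of $u$ massive.

Several ingredients are borrowed. The reduction behind \eqref{ansatz} is classical \cite{Maison,SS}. We use the DeTurck gauge, whose ellipticity for stationary black holes was observed in \cite{AKW}. The horizon is treated by a Wick rotation to complex tensors, as Chru\'sciel, Delay and Klinger \cite{CDK} did near static metrics with a negative cosmological constant. The field mass serves as the eigenvalue, as in \cite{CSR,SR}. Neutral modes due to continuous symmetries are removed by reversibility constraints, a device familiar from nonlinear wave problems (see, e.g., \cite{DPS}). Stationary perturbations of Kerr are controlled by a theorem of Andersson, H\"afner and Whiting \cite{AHW}.

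The plan of the paper is the following. Section \ref{S-reduction} derives the reduced system, and Section \ref{S-wick} rewrites it as an elliptic problem on a complete manifold. Section \ref{S-linear} analyzes the linearized operators, and Section \ref{S-persistence} solves the nonlinear system. The black holes are constructed in Section \ref{S-bh}, and their charges are compared in Section \ref{S-charges}. Section \ref{S-extensions} lists extensions and open cases.

\section{Reduction to an Einstein--wave map system}\label{S-reduction}

Let $S(u)=du_1^2+du_2^2-du_0^2$ be the pull-back by $u$ of the metric of the hyperbolic plane. Consider the system
\begin{equation}\label{EWM}
\Ric(g)=\tfrac12S(u),\qquad \Box_gu=(\tr_gS(u))\,u .
\end{equation}

\begin{lemma}\label{lem-reduction}
If $(g,u)$ solves \eqref{EWM}, then $\lambda^2g+H_{ij}(u)\,dy_idy_j$ is Ricci-flat for every constant $\lambda>0$. The second equation of \eqref{EWM} alone implies that $S-\frac12(\tr_gS)g$ is divergence-free.
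\end{lemma}

\begin{proof}
The system is invariant under $g\mapsto\lambda^2g$, so let $\lambda=1$. Since $\det H=1$, the mixed Ricci components of \eqref{ansatz} vanish and the other two blocks are
$$
\Ric(g)-\tfrac14\tr\big(H^{-1}dH\,H^{-1}dH\big),\qquad
-\tfrac12\big(\Box_gH-g^{\mu\nu}\partial_\mu H\,H^{-1}\partial_\nu H\big).
$$
The matrix $H^{-1}dH$ is traceless, so its square is $-\det(dH)\,I=S\,I$. The two blocks therefore vanish when $\Ric(g)=\frac12S$ and $\Box_gu_j=(\tr_gS)u_j$ for $j=0,1,2$. The equation for $u_0$ follows from the other two by applying $\Box_g$ to $u_0^2-|u|^2=1$. Finally, the divergence of $S-\frac12(\tr_gS)g$ equals $(\tr_gS)(u_1du_1+u_2du_2-u_0du_0)=0$.
\end{proof}

The Kerr metric of unit mass and spin $a\in(0,1)$ is
\begin{equation}\label{kerr}
g_a=-N^2dt^2+X(d\varphi-w\,dt)^2+\Sigma\Big(\frac{dr^2}{\Delta}+d\theta^2\Big),
\qquad N^2=\frac{\Sigma\Delta}{A},\quad X=\frac{A\sin^2\theta}{\Sigma},\quad w=\frac{2ar}{A},
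\end{equation}
where $\Sigma=r^2+a^2\cos^2\theta$, $\Delta=(r-r_+)(r-r_-)$, $r_\pm=1\pm\sqrt{1-a^2}$ and $A=(r^2+a^2)^2-a^2\Delta\sin^2\theta$. Its exterior is $\cE=\{r>r_+\}$. We put
$$
\Omega=w|_{r=r_+}=\frac{a}{2r_+},\qquad \kappa=\frac{r_+-r_-}{4r_+},\qquad
K=\partial_t+\Omega\,\partial_\varphi,\qquad \psi=\varphi-\Omega t .
$$
The background for \eqref{EWM} is $\bar g=g_a+k^{-2}dz^2$ on $\cE\times S^1$, where $z\in\R/2\pi\mathbb{Z}$ and $k>0$ is the bifurcation parameter. Its connection, wave operator and curvature are denoted by $\nabla$, $\Box$ and $\Rm$. Fix an integer $m\ge1$.

\begin{definition}\label{def-rev}
A real tensor field on $\cE\times S^1$ is reversible if it is invariant under translations of $t$ and $\varphi$ and under the four maps
$$
R_1:(t,\varphi)\mapsto(-t,-\varphi),\quad R_2:\theta\mapsto\pi-\theta,\quad R_3:z\mapsto-z,\quad R_4:z\mapsto z+\pi .
$$
The field $u$ is reversible if $u=F(r,\theta,z)e^{im\psi}$, where $F$ is real, even under $R_2$ and $R_3$, and odd under $R_4$.
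\end{definition}

If $u$ is reversible, so is the tensor $S(u)$. Write $g=\bar g+h$, and let $\xi^\rho=g^{\mu\nu}(\Gamma^\rho_{\mu\nu}(g)-\Gamma^\rho_{\mu\nu}(\bar g))$ be the DeTurck vector field. We first solve
\begin{equation}\label{deturck}
\cF_1:=2\Ric(g)-\Lie_\xi g-S(u)=0,\qquad \cF_2:=-\Box_gu+(\tr_gS(u))\,u=0 .
\end{equation}
Both expressions are reversible when $h$ and $u$ are. We recall the standard identities
\begin{equation}\label{structure}
2\Ric(g)-\Lie_\xi g=-g^{\mu\nu}\nabla_\mu\nabla_\nu h+Q(g)(\nabla h,\nabla h)+C(g)\Rm,\qquad
\Box_gu=g^{\mu\nu}\nabla_\mu\nabla_\nu u-\xi(u).
\end{equation}
Here $Q$ and $C$ are polynomial in $g^{\pm1}$ and $\bar g^{\pm1}$, and $C(\bar g)\Rm=0$. The linearization of \eqref{deturck} at $(h,u)=(0,0)$ is diagonal. It acts on $u$ as $-\Box$ and on $h$ as
\begin{equation}\label{lich}
Ph=-\Box h-2R_{\mu\alpha\nu\beta}h^{\alpha\beta}=2D\Ric(h)-\Lie_{\zeta(h)}\bar g,\qquad
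\zeta(h)=\operatorname{div}h-\tfrac12d\tr h .
\end{equation}

\section{Wick rotation and weighted spaces}\label{S-wick}

Let $s=\sqrt{r-r_+}$ and $\cN=\mathbb{C}\times S^2$, with coordinates $\sigma=se^{i\tau}$ and $(\theta,\psi)$. On $\cN\times S^1$ define the Riemannian metric and the one-form
\begin{equation}\label{ghat}
\hat g=\kappa^{-2}N^2d\tau^2+X\,d\psi^2+\Sigma\Big(\frac{dr^2}{\Delta}+d\theta^2\Big)+k^{-2}dz^2,
\qquad b=\kappa^{-1}(w-\Omega)\,d\tau .
\end{equation}
At $s=0$ the coefficients of $ds^2$ and $s^2d\tau^2$ both equal $4\Sigma/(r_+-r_-)$, and $w-\Omega$ is divisible by $s^2$. Hence $\hat g$ and $b$ are analytic. The metric is complete, and on the end of $\cN$ it differs from a flat metric on $\R^3\times S^1$ by $O(r^{-1})$. For background quantities, $O(r^{-n})$ includes the bounds $O(r^{-n-j})$ on the derivatives of order $j$. We write $\hat\nabla$ for the connection of $\hat g$ and $\cD=\hat\nabla^*\hat\nabla$ for the rough Laplacian along $\cN$. The volume element of $\cN$ is $\kappa^{-1}\Sigma\sin\theta\,dr\,d\tau\,d\theta\,d\psi$.

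Let $T$ be a $K$-invariant real tensor field on $\cE\times S^1$. Its components in the coframe $(dt,\,d\varphi-w\,dt,\,dr,\,d\theta,\,dz)$ are functions of $(r,\theta,\psi,z)$. We denote by $\hat T$ the complex, $\tau$-invariant tensor field on $\{s>0\}$ that has the same components in the coframe $(i\kappa^{-1}d\tau,\,d\psi,\,dr,\,d\theta,\,dz)$. This operation takes $\bar g$ to $\hat g$ and commutes with products and contractions. It is applied to $u$ through the real functions $u_1$ and $u_2$.

Equivalently, one substitutes $dt=i\kappa^{-1}d\tau$ in the coordinates $(t,r,\theta,\psi,z)$ and then applies the analytic bundle automorphism $J$ given on one-forms by $J\alpha=\alpha+i\alpha(\partial_\psi)b$.

\begin{lemma}\label{lem-wick}
There is an analytic tensor $\Theta=O(r^{-3})$ on $\cN$ such that
\begin{equation}\label{nabla}
\widehat{\nabla T}=\hat\nabla\hat T+i\,b\otimes\Lie_{\partial_\psi}\hat T+\Theta*\hat T ,
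\end{equation}
where $*$ denotes a sum of contractions. The tensor $\widehat{\Rm}$ is also analytic and $O(r^{-3})$.
\end{lemma}

\begin{proof}
The frame vector dual to $dt$ is $K+(w-\Omega)\partial_\psi$. On the components of $T$ it acts as $(w-\Omega)\partial_\psi$, which gives the second term in \eqref{nabla}. The two metrics have the same components in the two coframes. The structure equations differ only in $d(d\varphi-w\,dt)=-dw\wedge dt$, which corresponds to $-i\,db$. By the Koszul formula, the connection coefficients differ by a fixed linear combination of index permutations of $i\,\partial_\psi^\flat\otimes db$. This tensor is analytic and of order $r\cdot r^{-4}$.

The substitution $dt=i\kappa^{-1}d\tau$ is a constant rescaling of an ignorable coordinate, so it commutes with forming the curvature. It turns $\bar g$ into the analytic non-degenerate tensor $J^{-1}\hat g$. Hence $\widehat{\Rm}$ is analytic. Its decay is that of the Kerr curvature.
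\end{proof}

\begin{lemma}\label{lem-horizon}
Let $U=se^{-\kappa t}$ and $V=se^{\kappa t}$. If $\hat T$ is analytic on $\cN\times S^1$, then $T$ extends analytically, in the coordinates $(U,V,\theta,\psi,z)$, to $\{UV>-\eta\}$ for some $\eta>0$. If $T$ is a Lorentzian metric and $\hat T$ is non-degenerate, then $\{UV=0\}$ is a bifurcate Killing horizon of $K=\kappa(V\partial_V-U\partial_U)$.
\end{lemma}

\begin{proof}
Expand $J^{-1}\hat T$ near $\sigma=0$ in monomials in $\sigma,\bar\sigma,d\sigma,d\bar\sigma$, with coefficients that are tensors on $S^2\times S^1$. By $\tau$-invariance, each monomial has as many factors $\sigma,d\sigma$ as factors $\bar\sigma,d\bar\sigma$. On such a monomial, the substitution $d\tau=-i\kappa\,dt$ amounts to replacing $(\sigma,\bar\sigma)$ by $(V,U)$. So each component of $T$ has the form $U^nf$ or $V^nf$, where $n\ge0$ and $f$ is analytic in $UV$ near $0$ and on $S^2\times S^1$. This gives the extension.

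For a metric, the determinant depends on $(U,V)$ only through $UV$, and it is non-zero at $UV=0$. The components of $T(\partial_V,\cdot)$ other than $T_{UV}$ are divisible by $U$. Thus $\{U=0\}$ is null and generated by $K$, and likewise $\{V=0\}$.
\end{proof}

We fix $a_0\in(0,1)$ and compute all norms with $a=a_0$ and $k=1$. Let $\Pi$ be the average over $z$, and let $\nu>0$ be a small number chosen in Section \ref{S-linear}. For $\tau$-invariant tensors we define
$$
\|T\|_{H^n_\delta}=\sum_{j\le n}\|r^{j+\delta-3/2}\hat\nabla^jT\|_{L^2(\cN)},\qquad
\|T\|_{E^n}=\|e^{\nu r}T\|_{H^n(\cN\times S^1)},
$$
$$
\|T\|_{\cX^n_\delta}=\|\Pi T\|_{H^n_\delta}+\|(1-\Pi)T\|_{E^n}.
$$
On the end, $H^n_\delta$ is the usual weighted Sobolev space on $\R^3$ \cite{Bartnik}. Clearly $E^n\subset\cX^n_\delta$, and $\hat\nabla$ maps $\cX^n_\delta$ to $\cX^{n-1}_{\delta+1}$. For $n\ge3$ and $\delta,\delta'\ge0$, the Sobolev inequalities show that the products
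\begin{equation}\label{products}
\cX^n_\delta\times\cX^n_{\delta'}\to\cX^n_{\delta+\delta'},\qquad \cX^n_\delta\times E^n\to E^n
\end{equation}
are bounded, and that $|\hat\nabla^jT|\le Cr^{-\delta-j}\|T\|_{\cX^n_\delta}$ for $j\le n-3$.

Let $\cH^n_\delta$ be the real Banach space of reversible symmetric two-tensors, or of reversible one-forms, with $\hat T\in\cX^n_\delta$. Let $\cU^n$ be the space of reversible $u\in E^n$. In terms of $\hat T$, reversibility means invariance under a compact group of isometries of $\hat g$ and under complex conjugation composed with $\tau\mapsto-\tau$. These conditions do not depend on $a$, and the operator $\cD$ preserves them. From now on $\ell\ge6$ is an arbitrary fixed integer.

\begin{lemma}\label{lem-smooth}
For each $k_0>0$, the pair $(\cF_1,\cF_2)$ is a smooth map from a neighborhood of $(a,k,h,u)=(a_0,k_0,0,0)$ in $\R^2\times\cH^\ell_{1/2}\times\cU^\ell$ to $\cH^{\ell-2}_{5/2}\times\cU^{\ell-2}$. For every sufficiently small solution of \eqref{deturck}, the fields $\hat h$ and $u$ are analytic on $\cN\times S^1$.
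\end{lemma}

\begin{proof}
Insert \eqref{nabla} into \eqref{structure}. The operator $\Lie_{\partial_\psi}$ annihilates $\hat h$ and its derivatives. On $(u_1,u_2)$ and their derivatives it acts as a constant matrix. The coefficients $\hat g$, $b$, $\Theta$, $\widehat{\Rm}$ depend smoothly on $(a,k)$ in the classes $O(1)$, $O(1)$, $O(r^{-3})$, $O(r^{-3})$. The differences $(\hat g+\hat h)^{-1}-\hat g^{-1}$ and $u_0-1$ are convergent power series in the Banach algebras $\cX^\ell_{1/2}$ and $E^\ell$. The first claim now follows from \eqref{products}.

A solution is of class $C^3$ and satisfies an analytic quasilinear system on $\cN\times S^1$. The principal part is the scalar operator with coefficients $(\hat g+\hat h)^{-1}$, whose real part is positive definite. Morrey's theorem on nonlinear elliptic systems \cite{Morrey} gives analyticity.
\end{proof}

\section{Spectral theory for the linearized operators}\label{S-linear}

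In this section $a=a_0$. Since $\bar g^{-1}(d\psi,d\psi)=X^{-1}-|b|^2$, the variable $z$ separates on reversible fields $u$ as follows:
\begin{equation}\label{Tk}
-\Box u=T_ku:=L_mu-k^2\partial_z^2u,\qquad L_m=\cD-m^2|b|^2 .
\end{equation}
We regard $L_m$ as a self-adjoint operator on the functions $F(r,\theta)e^{im\psi}$ in $L^2(\cN)$ with $F$ real. The bound states in the next lemma are known \cite{Hod,SR}.

\begin{lemma}\label{lem-cloud}
The bottom of the spectrum of $L_m$ is a simple isolated eigenvalue $-k_m^2$ with $k_m>m\Omega$. Its profile $F_m$ is even under $R_2$ and positive for $r\ge r_+$, $0<\theta<\pi$. If $\nu$ is small, then
$$
u_*=F_m(r,\theta)\,e^{im\psi}\cos z
$$
belongs to $\cU^\ell$, and $T_{k_m}$ is an isomorphism between the $L^2$-orthogonal complements of $u_*$ in $\cU^\ell$ and $\cU^{\ell-2}$.
\end{lemma}

\begin{proof}
We have $|b|^2=(w-\Omega)^2/N^2=\Omega^2(1+2/r)+O(r^{-2})$, so the spectrum below $-m^2\Omega^2$ is discrete. For $0\ne\chi\in C_c^\infty(1,2)$, the function $\chi(r/R)\sin^m\theta\,e^{im\psi}$ has Rayleigh quotient at most $-m^2\Omega^2(1+R^{-1})+O(R^{-2})$. Taking $R$ large gives an eigenvalue below $-m^2\Omega^2$.

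The quadratic form $\int|dF|^2+m^2(X^{-1}-|b|^2)F^2$ is unchanged by $F\mapsto|F|$. The Harnack inequality on the connected set $\cN\cap\{0<\theta<\pi\}$ then shows that a ground state has no zeros there. It is therefore simple, and hence even. Since it lies below the essential spectrum, it decays exponentially with all derivatives.

A reversible $u$ contains only the modes $\cos jz$ with $j$ odd, on which $T_{k_m}=L_m+j^2k_m^2$. For $j\ge3$ this operator is at least $8k_m^2$. So $0$ is a simple isolated eigenvalue of $T_{k_m}$, and $T_{k_m}+\langle\cdot,u_*\rangle u_*$ is invertible from $H^\ell$ to $H^{\ell-2}$ on reversible fields. Conjugation by $e^{\nu r}$ changes this operator by $o(1)$ in norm as $\nu\to0$. The last claim follows.
\end{proof}

We turn to the operator $P$. The next two lemmas concern tensors on the four-dimensional Kerr exterior. The first is related to the argument of \cite{FW} against spurious solutions of the DeTurck equations.

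\begin{lemma}\label{lem-forms}
Let $\alpha$ be a reversible one-form on $\cE$ such that $\hat\alpha$ is smooth on $\cN$ and $\Box\alpha=0$. If $|\alpha|=O(r^{1/2})$ and $|\nabla\alpha|\to0$ as $r\to\infty$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Invariance under $R_1$ gives $\alpha=\alpha_rdr+\alpha_\theta d\theta$. On forms built from $r$ and $\theta$ alone, the codifferentials $\delta$ of $g_a$ and $\hat g$ agree. Since Kerr is Ricci-flat, $(d\delta+\delta d)\alpha=0$. The function $\delta\alpha$ is then harmonic on $\cN$ and tends to zero, so it vanishes.

Write $d\alpha=f\,\Sigma\Delta^{-1/2}dr\wedge d\theta$. The remaining equation $\delta d\alpha=0$ says that $f\sqrt\Delta\sin\theta$ is constant. As $|f|=|d\alpha|$ is bounded near the axis, $f=0$.

Since $\cN$ is simply connected, $\alpha=dv$. The function $v(r,\theta)$ is smooth on $\cN$, even under $R_2$, of size $O(r^{3/2})$, and satisfies
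$$
\partial_r(\Delta\partial_rv)+(\sin\theta)^{-1}\partial_\theta(\sin\theta\,\partial_\theta v)=0 .
$$
The coefficient of the Legendre polynomial $P_n(\cos\theta)$ in $v$ is bounded at $r_+$, so it is a multiple of $P_n\big((r-1)/\sqrt{1-a^2}\big)$. The growth bound excludes $n\ge2$, and parity excludes $n=1$. Thus $v$ is constant.
\end{proof}

We use the following result. It is the zero-frequency case of \cite[Theorem 6.1]{AHW}, with the b-Sobolev weight equal to $-1$. The Kerr family is parametrized by the mass and the angular momentum vector. It is written on $\{r\ge r_0\}$, where $r_-<r_0<r_+$, in coordinates $(t_*,r,\theta,\varphi_*)$ that are regular across the future horizon.

\begin{proposition}[Andersson--H\"afner--Whiting]\label{prop-AHW}
Let $h$ be a smooth $\partial_t$-invariant solution of $D\Ric(h)=0$ at $g_a$ on $\{r\ge r_0\}$, whose Cartesian components satisfy $r^{|\beta|-1}\partial^\beta h\in L^2(d^3x)$ for all $\beta$. Then
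\begin{equation}\label{AHW}
h=\dot g+\Lie_Yg_a ,
\end{equation}
where $\dot g$ is a derivative of the Kerr family with respect to its parameters, and $Y$ is a smooth $\partial_t$-invariant vector field with $r^{|\beta|-2}\partial^\beta Y\in L^2(d^3x)$ for all $\beta$.
\end{proposition}

\begin{lemma}\label{lem-tensors}
Let $h$ be a reversible symmetric two-tensor on $\cE$ with $\hat h\in H^\ell_{1/2}$ and $Ph=0$. Then $h=0$.
\end{lemma}

\begin{proof}
By elliptic regularity, $\hat h$ is analytic and lies in every $H^n_{1/2}$. The Bianchi identity applied to \eqref{lich} gives $\Box\zeta(h)=0$. By Lemma \ref{lem-forms}, $\zeta(h)=0$, and hence $D\Ric(h)=0$. By Lemma \ref{lem-horizon}, $h$ extends as a solution slightly across the future horizon, so \eqref{AHW} holds. After averaging over $\varphi$, the field $Y$ commutes with $\partial_\varphi$, and $\dot g$ changes only the mass and the magnitude of the spin.

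We claim that $\dot g=0$. To a metric $g'$ with Killing fields $\partial_t$ and $\partial_\varphi$ we attach, away from the axis, the three functions
$$
f_1=\frac{g'(\partial_t,\partial_\varphi)^2}{g'(\partial_\varphi,\partial_\varphi)}-g'(\partial_t,\partial_t),\qquad
f_2=-\frac{g'(\partial_t,\partial_\varphi)}{g'(\partial_\varphi,\partial_\varphi)},\qquad f_3=\Box_{g'}f_1 .
$$
Take $g'=g_a+\epsilon h$. At $U=V=0$, invariance under $K$ forces $g'$ to be the sum of a term $c\,dU\,dV$ and a metric on $S^2$. Replacing $\partial_t$ by $K$ does not change $f_1$, so $f_1=\kappa^2c\,UV+O((UV)^2)$. Likewise $f_2=\Omega+O(UV)$. Hence
$$
(f_1,f_2,f_3)=(0,\Omega,4\kappa^2)\quad\text{at }r=r_+
$$
for all small $\epsilon$. The same identity holds for every nearby Kerr metric, with its own $r_+$, $\Omega$ and $\kappa$. Let dots denote variations along $\dot g$. The variation of $f_j$ along $\Lie_Yg_a$ is $Y(f_j)$. Differentiating both identities and using \eqref{AHW}, we find
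$$
(0,\dot\Omega,8\kappa\dot\kappa)+(Y^r-\dot r_+)\,\partial_r(f_1,f_2,f_3)=0\quad\text{at }r=r_+ .
$$
Since $\partial_rf_1=\partial_rN^2\ne0$ there, $Y^r=\dot r_+$ on the horizon and $\dot\Omega=\dot\kappa=0$. The ratio $\Omega/\kappa=a/\sqrt{1-a^2}$ is scale invariant and has non-zero derivative in $a$, while $\kappa$ scales as the inverse of the mass. Therefore $\dot g=0$, and $Y^r=0$ on the horizon.

Now $h=\Lie_Yg_a$. Averaging this identity on $\cE$ over $R_1$ replaces $Y$ by $Y^r\partial_r+Y^\theta\partial_\theta$, in the coordinates of \eqref{kerr}. This field is smooth on $\cN$. Indeed, $Y^r\partial_r=(Y^r/2s^2)\,s\partial_s$, and $Y^\theta\partial_\theta$ is the reflection-even part of a smooth axisymmetric field on $S^2$ that depends smoothly on $r\ge r_+$. We average over $R_2$ as well. Sobolev embedding gives $|Y|=O(r^{1/2})$ and $|\nabla Y|=O(r^{-1/2})$. Finally $\Box Y^\flat=\zeta(h)=0$, so $Y=0$ by Lemma \ref{lem-forms}.
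\end{proof}

\begin{lemma}\label{lem-iso}
There is $k_*=k_*(a_0)$ with the following property. For each $k>k_*$ and all sufficiently small $\nu$, the operator $P$ on symmetric two-tensors and the operator $-\Box$ on one-forms are isomorphisms from $\cH^n_{1/2}$ to $\cH^{n-2}_{5/2}$, for $2\le n\le\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-wick}, both operators take the form
$$
\cD-k^2\partial_z^2+B_1*\hat\nabla+B_0 .
$$
Here $B_0$ and $B_1$ are $O(r^{-3})$ and independent of $z$ and $k$, and the first-order term differentiates along $\cN$ only. The operators commute with $\Pi$.

Let $\Pi T=0$. Since $T$ has period $\pi$ in $z$, we have $\|\partial_zT\|\ge2\|T\|$ in $L^2$. The real part of the quadratic form is therefore coercive on $H^1$ once $4k^2>\frac14\|B_1\|_\infty^2+\|B_0\|_\infty$. This condition defines $k_*$. The Lax--Milgram lemma and elliptic regularity give an isomorphism $H^n\to H^{n-2}$, which survives conjugation by $e^{\nu r}$ for small $\nu$.

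Let $\Pi T=T$. Since $\Delta\ge(r-r_+)^2$ and $\Sigma\le2r^2$, Hardy's inequality
$$
\int_{r_+}^\infty f^2\,dr\le4\int_{r_+}^\infty(r-r_+)^2(\partial_rf)^2\,dr,
$$
applied to $f=|T|$, gives $\|T/r\|^2\le8\|\hat\nabla T\|^2$. Thus $\cD$ is coercive on $H^1_{1/2}$. By rescaled interior estimates it is an isomorphism $H^n_{1/2}\to H^{n-2}_{5/2}$. The lower-order terms take values in $H^{n-1}_{7/2}$, which embeds compactly in $H^{n-2}_{5/2}$. Both operators therefore have index zero on reversible tensors.

It remains to check injectivity. By $R_3$, a one-form in the kernel has no $dz$ component, so it vanishes by Lemma \ref{lem-forms}. A two-tensor in the kernel is $h+f\,dz^2$ with $h$ a tensor on $\cE$. Here $h=0$ by Lemma \ref{lem-tensors}, and the decaying harmonic function $f$ vanishes by the maximum principle.
\end{proof}

\section{Persistence of the standing wave}\label{S-persistence}

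Choose $m_0=m_0(a_0)$ with $m_0\Omega\ge k_*$. For $m\ge m_0$ we have $k_m>k_*$, and we fix $\nu$ so that Lemmas \ref{lem-cloud} and \ref{lem-iso} both hold at $k=k_m$. The kernel of the linearized system is then spanned by $(0,u_*)$. Our first theorem continues this mode to the nonlinear system.

\begin{theorem}\label{thm-EWM}
Let $a_0\in(0,1)$, $m\ge m_0(a_0)$ and $\ell\ge6$. There is a smooth map $(a,\epsilon)\mapsto(k,h,u)\in\R\times\cH^\ell_{1/2}\times\cU^\ell$, defined near $(a_0,0)$, with the following properties.
\begin{itemize}
\item[(i)] The metric $g=g_a+k^{-2}dz^2+h$ and the field $u$ solve \eqref{EWM}. The fields $\hat h$ and $u$ are analytic, and they vanish for $\epsilon=0$.
\item[(ii)] As $(a,\epsilon)\to(a_0,0)$, we have $k\to k_m$ and $u/\epsilon\to u_*$.
\item[(iii)] On the end, the Cartesian components of $\Pi\hat h$ equal $c/r+h'$, where the constant $c$ and the remainder $h'\in H^\ell_{3/2}$ depend smoothly on $(a,\epsilon)$.
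\item[(iv)] For $a=a_0$ and $j\le\ell-3$,
$$
k=k_m+O(\epsilon^2),\qquad \|u-\epsilon u_*\|_{E^\ell}=O(|\epsilon|^3),\qquad |\hat\nabla^j\hat h|\le C\epsilon^2r^{-1-j}.
$$
\end{itemize}
\end{theorem}

\begin{proof}
By Lemmas \ref{lem-smooth} and \ref{lem-iso} and the implicit function theorem, the equation $\cF_1=0$ has a unique small solution $h=h(a,k,u)$. It is smooth, even in $u$, and zero for $u=0$. Substitution into $\cF_2$ gives a smooth map $\mathcal{G}(a,k,u)$ that is odd in $u$, with $\mathcal{G}(a_0,k,u)=T_ku+O(\|u\|^3)$.

Following \cite{CR}, write $u=\epsilon(u_*+v)$ with $v\perp u_*$, and consider
\begin{equation}\label{reduced}
\epsilon^{-1}\mathcal{G}\big(a,k,\epsilon(u_*+v)\big)=0 .
\end{equation}
The left side extends smoothly to $\epsilon=0$, is even in $\epsilon$, and vanishes at $(a,\epsilon,k,v)=(a_0,0,k_m,0)$. Its derivative in $(k,v)$ at this point is
$$
(\dot k,\dot v)\mapsto2k_m\dot k\,u_*+T_{k_m}\dot v ,
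$$
which is an isomorphism onto $\cU^{\ell-2}$ by Lemma \ref{lem-cloud}. So \eqref{reduced} determines $k$ and $v$ as smooth functions of $(a,\epsilon)$ that are even in $\epsilon$. This solves \eqref{deturck}, and it proves (ii) and the first two estimates in (iv). Analyticity follows from Lemma \ref{lem-smooth}.

Next we show that $\xi=0$. The Bianchi identity, the equation $\cF_1=0$ and the last part of Lemma \ref{lem-reduction} give
$$
\Box_g\xi^\flat+\Ric(g)(\xi,\cdot)=0,\qquad \xi^\flat\in\cH^{\ell-1}_{3/2}\subset\cH^{\ell-1}_{1/2}.
$$
By \eqref{products}, the operator on the left converges in norm, from $\cH^{\ell-1}_{1/2}$ to $\cH^{\ell-3}_{5/2}$, to the operator $\Box$ of Lemma \ref{lem-iso} as $(a,\epsilon)\to(a_0,0)$. It is therefore injective near that point. Hence $\xi=0$, which proves (i).

For (iii), let $h_0$ denote the Cartesian components of $\Pi\hat h$, cut off to the end and regarded as functions on $\R^3$. The $z$-average of $\cF_1=0$ reads $\Delta_{\R^3}h_0=f$. By \eqref{structure}, $f$ consists of exponentially decaying terms, of terms $O(r^{j-3})\partial^jh_0$ with $j\le2$, and of terms of the types $h_0\partial^2h_0$ and $(\partial h_0)^2$. If $h_0\in H^\ell_\delta$ with $0<\delta<1$, then $f\in H^{\ell-2}_{2+2\delta}$ by \eqref{products}.

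The operator $\Delta_{\R^3}:H^\ell_\delta\to H^{\ell-2}_{\delta+2}$ is an isomorphism for $0<\delta<1$. For $1<\delta<2$ it is an isomorphism onto the functions of zero integral \cite{Bartnik}. Starting from $\delta=\frac12$, we obtain first $h_0\in H^\ell_{3/4}$, then $f\in H^{\ell-2}_{7/2}$, and finally $h_0=c/r+h'$ on the end. Each step applies a fixed bounded linear operator to a smooth function of $(a,\epsilon)$. This proves (iii). Since $c$, $h'$ and $h$ are even in $\epsilon$ and vanish at $\epsilon=0$, the last estimate in (iv) follows.
\end{proof}

\section{Non-stationary black holes}\label{S-bh}

Let $\T^d=\R^d/\Lambda$ be any flat torus with $d\ge3$, and let $p\ne0$ satisfy $p\cdot\Lambda\subset2\pi\mathbb{Z}$. Choose orthonormal coordinates $y=(y_0,y_1,y_2,y')$ with $p\cdot y=|p|y_0$. Then $z=p\cdot y$ is well defined modulo $2\pi$ on $\T^d$. To a solution from Theorem \ref{thm-EWM} we associate the metric
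\begin{equation}\label{G}
G=\lambda^2(g_a+h)+dy_0^2+H_{ij}(u)\,dy_idy_j+|dy'|^2,\qquad \lambda=\frac{k}{|p|},
\end{equation}
on $\cE\times\T^d$. For $\epsilon=0$ it is the product of $\T^d$ with the Kerr metric of mass $\lambda$ and angular momentum $a\lambda^2$. We can now state the existence result.

\begin{theorem}\label{thm-bh}
Let $\T^d$ and $p$ be as above, let $a_0\in(0,1)$, and let $m\ge m_0(a_0)$. For $(a,\epsilon)$ close to $(a_0,0)$ with $\epsilon\ne0$, the metric \eqref{G} has the following properties.
\begin{itemize}
\item[(i)] It is an analytic Lorentzian solution of \eqref{EVE} with spacelike slices $\{t={\rm const}\}$. It extends analytically across a bifurcate Killing horizon with bifurcation surface $S^2\times\T^d$.
\item[(ii)] It differs from the flat metric of $\R^{1+3}\times\T^d$ by $O(r^{-1})$, with derivatives of order $j\le\ell-3$ of size $O(r^{-1-j})$. Its dependence on $t$ and $y$ decays exponentially in $r$. For $a=a_0$,
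$$
G=\lambda^2g_a+|dy|^2+\epsilon F_m(r,\theta)\cos(p\cdot y)\,{\rm Re}\big[e^{im(\varphi-\Omega t)}(dy_1-i\,dy_2)^2\big]+O(\epsilon^2/r).
$$
\item[(iii)] It is periodic in $t$ with period $2\pi/(m\Omega)$.
\item[(iv)] For every $R$, no Killing field of $G$ on $\{r>R\}$ is timelike throughout that region.
\end{itemize}
\end{theorem}

\begin{proof}
Since $\lambda^2k^{-2}dz^2=dy_0^2$, Lemma \ref{lem-reduction} shows that $G$ is Ricci-flat. The components of $h$ in the orthonormal frame adapted to \eqref{kerr} have the same moduli as those of $\hat h$, so they are uniformly small. This gives the signature of $G$ and of the slices. Lemma \ref{lem-horizon} gives the extension, which is Ricci-flat by analytic continuation. Part (ii) follows from Theorem \ref{thm-EWM} and from $H_{ij}\,dy_idy_j=u_0(dy_1^2+dy_2^2)+{\rm Re}[u(dy_1-i\,dy_2)^2]$. Part (iii) holds because $t$ enters only through $u=Fe^{im\psi}$.

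Suppose that $Z$ is a timelike Killing field on $\{r>R\}$. The translations orthogonal to $p$ form a compact subtorus of $\T^d$, which acts by isometries preserving the time orientation. The average of $Z$ over this subtorus is again a timelike Killing field, so we may assume that $Z$ commutes with $\partial_{y_1}$ and $\partial_{y_2}$. Then $Z$ annihilates the functions $G(\partial_{y_i},\partial_{y_j})=H_{ij}(u)$, and hence $Z(u)=0$. Away from the axis, the imaginary part of $e^{-im\psi}Z(u)=0$ is
$$
mF\,d\psi(Z)=0 .
$$
On the other hand, $G^{-1}(d\psi,d\psi)\to-\Omega^2/\lambda^2$ as $r\to\infty$, uniformly for $\frac\pi4\le\theta\le\frac{3\pi}4$. A timelike covector cannot annihilate a timelike vector. So $u$ vanishes on an open set, and by analyticity it vanishes everywhere. This contradicts Theorem \ref{thm-EWM}(ii).
\end{proof}

\begin{remark}
The standing wave is essential for (iv). If the fields depended on $(t,\varphi,z)$ only through $m\psi+z$, then $\partial_t+m\Omega\,\partial_z$ would be a Killing field. It would be timelike near infinity because $m\Omega<k$. This is the situation of the helical strings of \cite{DIMSW2}.
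\end{remark}

\begin{remark}
The quantity that oscillates is the shape of the torus, that is, the lengths of its closed curves. On the universal cover, a time translation can be compensated by a rotation of the $(y_1,y_2)$-plane. The resulting Killing field is spacelike for large $y_1^2+y_2^2$ and does not descend to $\T^d$. It does show that the scalar curvature invariants of $G$ are independent of $t$.
\end{remark}

\section{Black holes with equal mass and angular momentum}\label{S-charges}

We normalize the ADM mass and angular momentum by the volume of the torus:
$$
\mathcal{M}=\frac1{16\pi|\T^d|}\lim_{R\to\infty}\int_{r=R}(\partial_JG_{IJ}-\partial_IG_{JJ})\,n^I,\qquad
\mathcal{J}=\frac1{8\pi|\T^d|}\lim_{R\to\infty}\int_{r=R}{\rm II}(\partial_\varphi,n).
$$
Here $I,J$ run over all asymptotically Euclidean coordinates of the slice $\{t=0\}$, including those of the torus, $n$ is the outer unit normal, and ${\rm II}$ is the second fundamental form of the slice. For $\epsilon=0$ we have $\mathcal{M}=\lambda$ and $\mathcal{J}=a\lambda^2$. The momenta along the torus vanish for all the metrics \eqref{G}, by their block form and the symmetry $R_1$. The last theorem shows that these charges do not determine the black hole even up to finitely many choices.

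\begin{theorem}\label{thm-charges}
Let $\T^d$ be a flat torus with $d\ge3$. There is a dense set of pairs $(M,a)\in(0,\infty)\times(0,1)$ for each of which there is an infinite sequence of black holes $G_j$ with the properties (i)--(iv) of Theorem \ref{thm-bh}, such that
$$
\mathcal{M}(G_j)=M,\qquad \mathcal{J}(G_j)=aM^2,
$$
and the bifurcation surfaces of the $G_j$ are pairwise non-isometric. The sequence converges to the product of $\T^d$ with the Kerr metric of the same charges, in the sense that the tensors $\hat G_j$ converge in $C^3_{\rm loc}(\cN\times\T^d)$.
\end{theorem}

\begin{proof}
On each family \eqref{G}, the charges are smooth functions of $(a,\epsilon)$. For $\mathcal{M}$ this follows from Theorem \ref{thm-EWM}(iii). The integral defining $\mathcal{J}$ is, up to normalization, the Komar integral of the Killing field $\partial_\varphi$ of $g$. By Stokes' theorem and \eqref{EWM}, its limit differs from its value at a fixed radius by an integral of a component of $S(u)$. That integral converges exponentially and is smooth in $(a,\epsilon)$.

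Thus $q=(\mathcal{M},\mathcal{J}/\mathcal{M}^2)$ is a smooth map near $(a_0,0)$. Its second component satisfies $q_2(a,0)=a$, and
$$
q(a_0,0)=\big(k_m(a_0)/|p|,\;a_0\big).
$$
These bifurcation points are dense in $(0,\infty)\times(0,1)$. Indeed, $k_m(a_0)\to\infty$ as $m\to\infty$, and $p$ may be replaced by any positive integer multiple.

Let $D_0$ be a closed disc in $(0,\infty)\times(0,1)$. We find a point of $D_0$ and a sequence of solutions with $\epsilon\ne0$ that have these charges and converge to the corresponding Kerr product. There are two cases.

Suppose first that, for some family bifurcating from an interior point of $D_0$, the Jacobian of $q$ vanishes identically near $(a_0,0)$. Since $\partial_aq_2\ne0$, the map $q$ has constant rank one there. Its level set through $(a_0,0)$ is then a curve $a=a(\epsilon)$, and any sequence $0\ne\epsilon_j\to0$ on this curve will do.

Otherwise, every family bifurcating from an interior point of $D_0$ has points arbitrarily close to $(a_0,0)$, with $\epsilon\ne0$, at which $q$ is a local diffeomorphism. Fix a distance that induces the $C^3_{\rm loc}$ topology. Given a closed disc $D_{j-1}\subset D_0$, choose a bifurcation point in its interior. We obtain a closed disc $D_j\subset D_{j-1}$ of diameter less than $1/j$ with the following property: each point of $D_j$ is the value of $q$ at a solution with $\epsilon\ne0$ that lies within distance $1/j$ of a Kerr product with parameters in $D_{j-1}$. The common point of the discs $D_j$ has the required sequence.

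It remains to distinguish the bifurcation surfaces $B_j=\{s=0\}$. For a metric on $B=S^2\times\T^d$, define the isometry invariant
$$
I(B)=\max\big\{\|\nabla\alpha\|_{L^2}:\ \alpha\text{ a harmonic one-form on }B,\ \|\alpha\|_{L^2}=1\big\}.
$$
The metrics of $B_j$ converge in $C^3$ to a product metric, whose harmonic one-forms are parallel. By elliptic estimates, $I(B_j)\to0$.

On $B_j$ the closed form $dy_1$ is harmonic, because the metric is block diagonal and independent of $y_1$ and $y_2$. Its squared length is $u_0-u_1$. This is not constant, since $u/\epsilon$ is close to $u_*$ and $F_m>0$ on the horizon away from the axis. So $dy_1$ is not parallel, and $I(B_j)>0$. We pass to a subsequence along which $I(B_j)$ is strictly decreasing.
\end{proof}

\section{Extensions and open cases}\label{S-extensions}

We close with the scope of the construction.

{\em Other internal spaces.} The product of $G$ with a compact Ricci-flat manifold is again a vacuum black hole, and the proof of Theorem \ref{thm-bh}(iv) applies to it unchanged. This covers, for instance, the eleven-dimensional compactification on $\T^3\times K3$.

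{\em Small azimuthal numbers.} The condition $m\ge m_0$ is used only in Lemma \ref{lem-iso}, where it excludes a resonance between the even harmonics in $z$ and a mode of Gregory--Laflamme type \cite{GL}. Theorems \ref{thm-EWM} and \ref{thm-bh} hold for any $m\ge1$ for which the conclusion of that lemma holds at $k=k_m$.

{\em One or two compact dimensions.} The ansatz \eqref{ansatz} needs one direction for the standing wave and two for its polarization. Our argument does not decide whether non-stationary time-periodic black holes of finite mass exist on $\R^{1+3}\times\T^d$ for $d=1$ or $d=2$.

{\em Large amplitudes and stability.} The range of $\epsilon$ obtained here depends on $m$. Extending Theorem \ref{thm-charges} from a dense set to all subextremal charges would require control of the branches that is uniform in $m$. We have also not studied the dynamical stability of the new solutions.

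\begin{thebibliography}{99}

\bibitem{AKW} A. Adam, S. Kitchen, and T. Wiseman, ``A numerical approach to finding general stationary vacuum black holes'', Class. Quantum Grav. {\bf 29}, 165002 (2012)

\bibitem{AS} S. Alexakis and V. Schlue, ``Non-existence of time-periodic vacuum space-times'', J. Differential Geom. {\bf 108}, 1--62 (2018)

\bibitem{AHW} L. Andersson, D. H\"afner, and B.F. Whiting, ``Mode analysis for the linearized Einstein equations on the Kerr metric: the large $\mathfrak{a}$ case'', J. Eur. Math. Soc. {\bf 28}, 3919--3981 (2026); arXiv:2207.12952

\bibitem{Bartnik} R. Bartnik, ``The mass of an asymptotically flat manifold'', Comm. Pure Appl. Math. {\bf 39}, 661--693 (1986)

\bibitem{BST} J. Bi\v{c}\'ak, M. Scholtz, and P. Tod, ``On asymptotically flat solutions of Einstein's equations periodic in time: I. Vacuum and electrovacuum solutions'', Class. Quantum Grav. {\bf 27}, 055007 (2010)

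\bibitem{CL} V. Cardoso and J.P.S. Lemos, ``New instability for rotating black branes and strings'', Phys. Lett. B {\bf 621}, 219--223 (2005)

\bibitem{Carter} B. Carter, ``Axisymmetric black hole has only two degrees of freedom'', Phys. Rev. Lett. {\bf 26}, 331--333 (1971)

\bibitem{CSR} O. Chodosh and Y. Shlapentokh-Rothman, ``Time-periodic Einstein--Klein--Gordon bifurcations of Kerr'', Comm. Math. Phys. {\bf 356}, 1155--1250 (2017)

\bibitem{CDK} P.T. Chru\'sciel, E. Delay, and P. Klinger, ``Non-singular spacetimes with a negative cosmological constant: IV. Stationary black hole solutions with matter fields'', arXiv:1708.04947 (2017)

\bibitem{CR} M.G. Crandall and P.H. Rabinowitz, ``Bifurcation from simple eigenvalues'', J. Funct. Anal. {\bf 8}, 321--340 (1971)

\bibitem{DIMSW1} \'O.J.C. Dias, T. Ishii, K. Murata, J.E. Santos, and B. Way, ``Gregory--Laflamme and superradiance encounter black resonator strings'', arXiv:2212.01400 (2022)

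\bibitem{DIMSW2} \'O.J.C. Dias, T. Ishii, K. Murata, J.E. Santos, and B. Way, ``Superradiance and black resonator strings encounter helical black strings'', arXiv:2302.09085 (2023)

\bibitem{DS} \'O.J.C. Dias and J.E. Santos, ``Separation of variables for massive spin-2 fields on the Kerr black hole'', arXiv:2610.40780 (2026)

\bibitem{DSW} \'O.J.C. Dias, J.E. Santos, and B. Way, ``Black holes with a single Killing vector field: black resonators'', J. High Energy Phys. {\bf 12}, 171 (2015)

\bibitem{DPS} T. Dohnal, D. Pelinovsky, and G. Schneider, ``Coupled-mode equations and gap solitons in a two-dimensional nonlinear elliptic problem with a separable periodic potential'', J. Nonlinear Sci. {\bf 19}, 95--131 (2009)

\bibitem{FW} P. Figueras and T. Wiseman, ``On the existence of stationary Ricci solitons'', Class. Quantum Grav. {\bf 34}, 145007 (2017)

\bibitem{GS} G.W. Gibbons and J.M. Stewart, ``Absence of asymptotically flat solutions of Einstein's equations which are periodic and empty near infinity'', in {\em Classical General Relativity} (Cambridge University Press, 1984)

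\bibitem{GL} R. Gregory and R. Laflamme, ``Black strings and $p$-branes are unstable'', Phys. Rev. Lett. {\bf 70}, 2837--2840 (1993)

\bibitem{HR} C.A.R. Herdeiro and E. Radu, ``Kerr black holes with scalar hair'', Phys. Rev. Lett. {\bf 112}, 221101 (2014)

\bibitem{Hintz} P. Hintz, ``Nonlinear stability of subextremal Kerr black holes'', arXiv:2606.28253 (2026)

\bibitem{Hod} S. Hod, ``Stationary scalar clouds around rotating black holes'', Phys. Rev. D {\bf 86}, 104026 (2012)

\bibitem{Maison} D. Maison, ``Ehlers--Harrison-type transformations for Jordan's extended theory of gravitation'', Gen. Relativ. Gravit. {\bf 10}, 717--723 (1979)

\bibitem{MP} D. Marolf and B.C. Palmer, ``Gyrating strings: a new instability of black strings?'', Phys. Rev. D {\bf 70}, 084045 (2004)

\bibitem{Morrey} C.B. Morrey, ``On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I'', Amer. J. Math. {\bf 80}, 198--218 (1958)

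\bibitem{SS} J. Scherk and J.H. Schwarz, ``How to get masses from extra dimensions'', Nucl. Phys. B {\bf 153}, 61--88 (1979)

\bibitem{SR} Y. Shlapentokh-Rothman, ``Exponentially growing finite energy solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes'', Comm. Math. Phys. {\bf 329}, 859--891 (2014)

\bibitem{Szeftel} J. Szeftel, ``Kerr stability in the full subextremal range'', arXiv:2609.40068 (2026)

\end{thebibliography}
\end{document}
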